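\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[title]{appendix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Co-adapted couplings of subRiemannian Brownian motions: success in step two, failure in step three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\'en\'efice constructed a successful co-adapted coupling of subelliptic Brownian motions on $SU(2)$. We show that such a coupling exists, with an exponential tail, on every compact connected subRiemannian manifold of step two, and also in rank two and step three. The restriction on the step cannot be removed. On the free nilpotent groups of rank and step at least three, and on their compact quotients, two co-adapted Brownian motions started from distinct points almost surely never meet. This disproves Kendall's conjecture on the coupling of iterated integrals in every dimension $d\geq3$. We also prove that conjecture in dimension one.
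\end{abstract}

\section{Introduction}

A coupling $(X_t,X'_t)_t$ of two copies of a diffusion is \emph{co-adapted} if each copy keeps its Markov property given the past of both. Every Markovian coupling is of this kind. The coupling is \emph{successful} if the meeting time
\[
\tau:=\inf\{t\geq0\ |\ X_t=X'_t\}
\]
is almost surely finite. The main theorem of B\'en\'efice \cite{Ben1} states that the subelliptic Brownian motion on $SU(2)$ has a successful co-adapted coupling. Her proof uses the Hopf fibration and the area swept on the sphere. We ask here how far this theorem extends. It turns out that no symmetry is needed, and that the decisive quantity is the number of brackets required in H\"ormander's condition.

\subsection{Motivation}

The first successful co-adapted couplings of hypoelliptic diffusions are due to Ben Arous, Cranston and Kendall \cite{BCK}, for the Kolmogorov diffusion and the Heisenberg group. Kendall and Price \cite{KP} coupled a real Brownian motion together with finitely many iterated time integrals. Kendall \cite{K07} coupled a Brownian motion in $\R^d$ together with all its L\'evy areas, which settles the free nilpotent groups of step two; see \cite{K10} for tail estimates. He then formulated the following conjecture.

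\medskip
\noindent\textbf{Conjecture} (Kendall \cite{K07})\textbf{.} \emph{A Brownian motion in $\R^d$ and any finite set of its iterated path and time integrals admit a successful co-adapted coupling, from any algebraically compatible initial conditions.}
\medskip

Banerjee and Kendall \cite{BK} studied polynomial integrals of a planar Brownian motion. They raised the question for diffusions satisfying the parabolic H\"ormander condition, and singled out the free nilpotent groups as the next case. All these constructions, like that of \cite{Ben1}, rely on explicit formulas for a particular model.

More recent work has mostly turned to couplings that look into the future. We refer to \cite{BGM} for the Heisenberg group, to \cite{Ben2,LN} for $SU(2)$ and $SL(2,\R)$, and to \cite{Ben3,ABBF} for step two Carnot groups. On $SU(2)$ these couplings have exponential tails. Co-adapted couplings are known to have quantitative limitations. They can be slower than general couplings \cite{BGM,BCS}, and on the Heisenberg group they cannot keep two horizontally separated Brownian motions at bounded distance \cite{BJ}. To our knowledge, there was no example of a H\"ormander diffusion that can be coupled successfully, but not in a co-adapted way.

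\subsection{Main results}

The definitions used below are recalled in Section \ref{sec:prelim}. Our first result contains the theorem of \cite{Ben1} and adds a rate to it. It also covers every compact connected contact subRiemannian manifold.

\begin{thm}\label{thm:compact}
Let $M$ be a compact connected subRiemannian manifold, endowed with a subLaplacian. Suppose that $M$ has step at most $2$, or that it has rank $2$ and step at most $3$. There are $C,c,\gamma>0$ such that any $x,x'\in M$ are the starting points of a co-adapted coupling of Brownian motions with
\[
\pr(\tau>t)\leq C\,d_{cc}(x,x')^{\gamma}e^{-ct}\qquad\text{for all }t\geq1.
\]
\end{thm}

The second result shows that the hypothesis on the step is needed. We write $\F_{d,s}$ for the free nilpotent group of rank $d$ and step $s$.

\begin{thm}\label{thm:polar}
Let $d\geq3$ and $s\geq3$. Let $M$ be $\F_{d,s}$, or the compact quotient of $\F_{d,s}$ by a lattice. For every co-adapted coupling of Brownian motions on $M$ started from two distinct points, $\tau=\infty$ almost surely.
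\end{thm}

On the compact quotients the heat kernel is positive, so successful couplings exist by Doeblin's argument. The obstruction is therefore co-adaptedness itself.

Theorem \ref{thm:compact} is deduced from a local statement, which allows a drift and a non-constant rank. Let $C_b^\infty$ be the space of vector fields on $\R^N$ that are bounded together with all their derivatives.

\begin{thm}\label{thm:local}
Let $V_0,\dots,V_d\in C_b^\infty$ and $L=\frac12\sum_{i=1}^dV_i^2+V_0$. Suppose that one of the following holds at $x_0\in\R^N$:
\begin{enumerate}[label=(\alph*)]
\item the fields $V_i$ and $[V_i,V_j]$, $1\leq i,j\leq d$, span $\R^N$;
\item $d=2$, the brackets of $V_1,V_2$ of length at most $3$ span $\R^N$, and $V_0$ is a smooth combination of $V_1,V_2$ near $x_0$;
\item $d=1$, and $V_1$ and its iterated brackets with $V_0$ and $V_1$ span $\R^N$.
\end{enumerate}
There are $C,\gamma>0$ such that any $x,x'$ near $x_0$ are the starting points of a co-adapted coupling of $L$-diffusions with
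\[
\pr\big(\tau>C|x-x'|^\gamma\big)\leq C|x-x'|^\gamma .
\]
\end{thm}

Condition (c) is the full parabolic H\"ormander condition for a scalar noise. For Kendall's conjecture we obtain the following.

\begin{cor}\label{cor:kendall}
Kendall's conjecture is true for $d=1$. It is false for every $d\geq3$, already for the Brownian motion together with its double and triple Stratonovich integrals.
\end{cor}

For $d=1$, this adds the mixed integrals, such as $\int B_t^2\,dt$, to the time integrals treated in \cite{KP}.

Theorems \ref{thm:compact} and \ref{thm:polar} together decide, for every rank $d$ and step $s$ except $d=2$ with $s\geq4$, whether all compact connected manifolds of that type have successful co-adapted couplings. We do not settle the remaining case, nor Kendall's conjecture for $d=2$; see \cite{BK} for polynomial integrals in that dimension. The couplings that we construct are not Markovian, and we have not optimised $\gamma$.

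The constructions use the reflection coupling \cite{LR} and the rotation couplings of \cite{K07}. We apply them as small perturbations of the synchronous coupling, during very short times, so that only Taylor expansions of the coefficients matter. For Theorem \ref{thm:polar}, we exhibit a homogeneous norm $\rho$ on a group of dimension $11$ such that $\log\rho(X_t^{-1}X'_t)$ is a local submartingale under \emph{every} co-adapted coupling. The identity is then polar, as the origin is for a planar Brownian motion. The norm is of the type introduced by Hebisch and Sikora \cite{HS}, with an ellipsoid as unit ball.

\subsection{Organisation of the paper}

Section \ref{sec:prelim} fixes the setting. Section \ref{sec:steer} explains in which directions the difference of two nearby diffusions can be moved. Section \ref{sec:success} proves Theorems \ref{thm:local} and \ref{thm:compact} and the first half of Corollary \ref{cor:kendall}. Section \ref{sec:failure}, which is independent of Sections \ref{sec:steer} and \ref{sec:success}, proves Theorem \ref{thm:polar} and the second half. Some short time expansions are derived in Appendix \ref{app}.

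\section{Preliminaries}\label{sec:prelim}

\subsection{The subRiemannian structure}

A subRiemannian manifold of rank $d$ is a manifold $M$ with a bracket generating subbundle $\mathcal H\subset TM$ of rank $d$ and a scalar product on $\mathcal H$. It has step at most $s$ if the brackets of length at most $s$ of sections of $\mathcal H$ span each tangent space. The Carnot--Carath\'eodory distance is denoted by $d_{cc}$. In coordinates, $[V,W]=DW\,V-DV\,W$.

We call \emph{subLaplacian} any operator which locally reads
\[
L=\frac12\sum_{i=1}^dV_i^2+V_0,
\]
with $(V_1,\dots,V_d)$ an orthonormal frame of $\mathcal H$ and $V_0$ a section of $\mathcal H$. This includes the subLaplacian associated with any smooth volume. A Brownian motion is a diffusion generated by $L$.

\subsection{The groups $\F_{d,s}$ and $\G$}

The group $\F_{d,s}$ is the simply connected Lie group whose Lie algebra is free nilpotent of step $s$ on generators $e_1,\dots,e_d$. Its Brownian motion solves $dX=X\circ dB$, where $B=\sum B^ie_i$ is a standard Brownian motion in $\R^d$. Knowing $X_t$ amounts to knowing $B_t$ and its iterated Stratonovich integrals of length at most $s$. The structure constants are rational, so $\F_{d,s}$ has lattices, by Malcev's criterion. We take quotients by lattices on the left.

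Let $\mathcal S$ be the space of symmetric $3\times3$ matrices of trace zero, with $|z|^2=\tr z^2$. For $a,p\in\R^3$ put
\[
a\odot p:=\tfrac12(ap^T+pa^T)-\tfrac13(a\cdot p)I\in\mathcal S .
\]
Then $\langle z,a\odot p\rangle=a\cdot zp$ for $z\in\mathcal S$, and
\begin{equation}\label{eq:odot}
\langle a\odot p,b\odot q\rangle=\tfrac12(a\cdot b)(p\cdot q)+\tfrac12(a\cdot q)(b\cdot p)-\tfrac13(a\cdot p)(b\cdot q).
\end{equation}
In particular $|a\odot p|^2=\frac12|a|^2|p|^2+\frac16(a\cdot p)^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:zbounds}
|zp|^2\leq\tfrac23|z|^2|p|^2,\qquad |p\cdot zq|\leq\tfrac1{\sqrt2}|z||p||q|\quad\text{if }p\perp q .
\end{equation}

We define a graded Lie algebra $\R^3\oplus\R^3\oplus\mathcal S$ of step three. For $p,q$ in the first layer and $a$ in the second, set
\[
[p,q]=p\times q\quad\text{(second layer)},\qquad[a,p]=a\odot p\quad\text{(third layer)}.
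\]
The Jacobi identity holds because the sum of $(p\times q)r^T$ over the cyclic permutations of $(p,q,r)$ is a multiple of $I$. Let $\G$ be the corresponding simply connected group, a quotient of $\F_{3,3}$. Its Brownian motion solves $dX=X\circ dB$, with $B$ a standard Brownian motion in the first layer.

\subsection{Co-adapted couplings}

Formally, $(X,X')$ is a co-adapted coupling if both processes solve the martingale problem for $L$ with respect to one filtration. Such couplings can be concatenated at stopping times. On $\F_{d,s}$ and $\G$, co-adaptedness means that the driving processes $B$ and $B'$ are Brownian motions in one filtration. In that case
\begin{equation}\label{eq:K}
d\langle B'^i,B^j\rangle_t=K_{ij}(t)\,dt,
\end{equation}
where $K$ is predictable and has operator norm at most $1$. The matrices of norm at most $1$ form the convex hull of the orthogonal group; see \cite[Section 2]{K07}.

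\section{Steering the difference of two diffusions}\label{sec:steer}

In this section $V_0,\dots,V_d\in C_b^\infty$ are fixed, and
\[
dX=\sum_{l=0}^dV_l(X)\circ dB^l,\qquad dX'=\sum_{l=0}^dV_l(X')\circ dB'^l,\qquad \Delta:=X'-X,
\]
with $B^0_t=B'^0_t=t$. We always take $B'=\int R\,dB$, with $R$ a predictable process of orthogonal matrices, so the coupling is co-adapted.

A \emph{move} is a choice of $R$ and of a bounded stopping time $T$, its duration. Our moves depend measurably on the starting points and on their parameters, so they can be performed one after another. If the conditions required to start a move are not met, it is skipped. Constants depend only on the vector fields involved.

\subsection{Steerable vector fields}

\begin{defi}\label{def:steer}
A field $W\in C_b^\infty$ is \emph{steerable} if there is $k\geq2$ with the following property. Whenever
\begin{equation}\label{eq:small}
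0<\eta\leq1/k,\qquad 0<\eps\leq\eta^k,\qquad|\Delta_0|\leq\eps,\qquad|\delta|\leq\eps,
\end{equation}
there is a move of duration $T\leq\eta$ such that, with probability at least $1-\eta$,
\[
|X_T-X_0|\leq\eta\qquad\text{and}\qquad|\Delta_T-\Delta_0-\delta W(X_0)|\leq\eta\eps .
\]
We say that this move \emph{steers by $\delta W(X_0)$ at scale $\eps$ with accuracy $\eta$}.
\end{defi}

\begin{rem}\label{rem:power}
It is enough to obtain, for some constants $C,c>0$,
\[
T\leq C\eta^c,\qquad\pr\big(|\Delta_T-\Delta_0-\delta W(X_0)|>C\eta^c\eps\big)\leq C\eta^c .
\]
Indeed, one applies this with $\eta^m$ in place of $\eta$, where $mc\geq4$, and increases $k$. The condition on $X_T$ then follows from $\esp|X_T-X_0|^2\leq C\,\esp T$.
\end{rem}

\begin{lem}\label{lem:sum}
Let $W_1,\dots,W_n$ be steerable. For some $k$, under \eqref{eq:small} with $\delta\in\R^n$, one can steer by $\sum_l\delta_lW_l(X_0)$ at scale $\eps$ with accuracy $\eta$. In particular, steerable fields form a vector space.
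\end{lem}

\begin{proof}
Steer successively by $\delta_1W_1,\dots,\delta_nW_n$, at scale $C\eps$ and with accuracy $\eta$, where $C=1+\sum_l(\|W_l\|_\infty+1)$. This is allowed if $k$ is large. Outside an event of probability $n\eta$, at the start of each move we have $|\Delta|\leq C\eps$ and $|X-X_0|\leq n\eta$. The $W_l$ are Lipschitz, so the total error is $O(\eta\eps)$. Remark \ref{rem:power} applies.
\end{proof}

The next lemma shows that it suffices to move in the right direction on average.

\begin{lem}\label{lem:average}
Let $W\in C_b^\infty$. Suppose that there are $C,c,k$ such that, under \eqref{eq:small}, there exist a move of duration $T\leq C\eta^c$ and a random vector $\Xi$, known at time $T$, with
\[
\esp\,\Xi=W(X_0),\qquad\esp|\Xi|^2\leq C,\qquad\pr\big(|\Delta_T-\Delta_0-\delta\,\Xi|>C\eta^c\eps\big)\leq C\eta^c .
\]
Then $W$ is steerable.
\end{lem}

\begin{proof}
As in Remark \ref{rem:power}, we may replace $C\eta^c$ by $\eta$ in the hypothesis and include $|X_T-X_0|\leq\eta$ in the favourable event. Given $\eta$ and $\eps$, set
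\[
n=\lceil\eta^{-3}\rceil,\qquad\eta'=\eta^2/n,\qquad\eps'=3\eps/\eta .
\]
If $\eps$ is below a large enough power of $\eta$, then $\eps'\leq\eta'^k$. Perform $n$ moves with parameters $(\eta',\eps',\delta/n)$. Let $x_l$ be the position of $X$ when the $l$-th move starts and let $\Xi_l$ be its random vector. For a skipped move, put $\Xi_l=W(x_l)$.

The vectors $\Xi_l-W(x_l)$ are martingale differences with bounded second moments. Hence, outside an event of probability $O(\eta)$, every move performed satisfies its estimates and
\[
\frac1n\sum_l|\Xi_l|\leq\frac1\eta,\qquad\Big|\frac1n\sum_l\big(\Xi_l-W(x_l)\big)\Big|\leq\eta .
\]
By induction, each move then starts with $|\Delta|\leq\eps+\eps/\eta+n\eta'\eps'\leq\eps'$, so none is skipped. Moreover $|x_l-X_0|\leq n\eta'\leq\eta$ and $n\eta'\eps'=3\eta\eps$. The final difference is thus $\Delta_0+\delta W(X_0)+O(\eta\eps)$, and the total duration is at most $\eta$.
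\end{proof}

\subsection{Some steerable vector fields}

We write $O_2(r)$ for a random quantity whose $L^2$ norm is at most $Cr$. Let $\Phi_t$ be the derivative of $X_t$ with respect to its starting point. In the following lemma, proved in Appendix \ref{app}, the indices $j,l$ run from $1$ to $d$.

\begin{lem}\label{lem:taylor}
Let $0<t\leq1$ and let $T\leq t$ be a stopping time.
\begin{enumerate}[label=(\alph*)]
\item $X_T=X_0+\sum_lV_l(X_0)B^l_T+O_2(t)$, and likewise for $X'$ and $B'$. Also $\Phi_T=I+O_2(\sqrt t)$.
\item Let $J$ be a fixed antisymmetric matrix, $\beta=JB$ and $B'=e^{\vartheta J}B$ with $|\vartheta|\leq1$. Then $\Delta_T=\Phi_T\Delta_0+\vartheta U_T+O_2(|\Delta_0|^2+\vartheta^2)$, where
\[
U_T=\sum_j\beta^j_TV_j(X_T)+\sum_{j,l}[V_j,V_l](X_0)\int_0^T\beta^j\circ dB^l+O_2(t^{3/2}).
\]
\item For $W\in C_b^\infty$,
\begin{align*}
\Phi_TW(X_0)={}&W(X_T)+\sum_jB^j_T[W,V_j](X_T)+T\,[W,V_0](X_0)\\
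&+\sum_{j,l}[[W,V_j],V_l](X_0)\int_0^TB^j\circ dB^l+O_2(t^{3/2}).
\end{align*}
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:steer}
\begin{enumerate}[label=(\roman*)]
\item The fields $V_1,\dots,V_d$ are steerable.
\item The fields $[V_i,V_{i'}]$, $1\leq i,i'\leq d$, are steerable.
\item If $W$ and $[W,V_1],\dots,[W,V_d]$ are steerable, then so is
\[
\mathcal TW:=[W,V_0]+\frac12\sum_{j=1}^d[[W,V_j],V_j].
\]
\item If $d=1$ and $W$ is steerable, then so is $[W,V_1]$.
\end{enumerate}
\end{prop}

\begin{proof}
We assume \eqref{eq:small} with $k$ large. By Chebyshev's inequality, a remainder $O_2(\eta\eps)$ is at most $\sqrt\eta\,\eps$ outside an event of probability $O(\eta)$. Such remainders are therefore harmless in Remark \ref{rem:power} and Lemma \ref{lem:average}.

(i) \emph{Reflection.} Let $t=\eps^2/\eta^2$. Take $dB'^i=-dB^i$ and keep the other coordinates synchronous. Stop when $B'^i-B^i$ reaches $\delta$, or at time $t$ at the latest. The level is missed with probability $O(|\delta|/\sqrt t)=O(\eta)$. When it is reached, Lemma \ref{lem:taylor}(a) gives
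\[
\Delta_T=\Delta_0+\delta V_i(X_0)+O_2(\eps\sqrt t+t).
\]
The remainder is $O_2(\eta\eps)$, and Remark \ref{rem:power} applies.

(ii) \emph{Rotation.} Let $i\neq i'$, and let $J_{ii'}=-J_{i'i}=1$ be the only non-zero entries of $J$. Put $t=\eta^4$ and $\vartheta=\delta/t$, and take $B'=e^{\vartheta J}B$ up to time $t$. By Lemma \ref{lem:taylor}(b),
\[
\Delta_t=\Delta_0+\frac\delta t\sum_j\beta^j_tV_j(X_t)+\delta\,\Xi+O_2\big(\eps\sqrt t+\eps^2/t^2\big),
\]
where
\[
\Xi=\frac1t\sum_{j,l}[V_j,V_l](X_0)\int_0^t\beta^j\circ dB^l .
\]
The remainder is $O_2(\eta\eps)$. The second moment of $\Xi$ is bounded, and
\[
\esp\,\Xi=\frac12\sum_{j,l}J_{jl}[V_j,V_l](X_0)=[V_i,V_{i'}](X_0).
\]
Outside an event of probability $O(\eta)$, we have $|\beta_t|\leq1$ and $|\Delta_t|\leq C\eps/t$. Using (i) and Lemma \ref{lem:sum}, steer by $-\frac\delta t\sum_j\beta_t^jV_j(X_t)$ at scale $C\eps/t$ with accuracy $\eta t$. This is allowed for $k$ large and adds an error $O(\eta\eps)$. Lemma \ref{lem:average} concludes.

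(iii) Let $t=\eta^4$ and $x=X_0$. First steer by $\frac\delta tW(x)$ at scale $\eps/t$ with accuracy $\eta t$. With probability at least $1-\eta t$, the new position $x_1$ satisfies $|x_1-x|\leq\eta t$, and the new difference is $\Delta_0+\frac\delta tW(x_1)+O(\eta\eps)$.

Next, whatever the outcome, use the synchronous coupling during a time $t$. Let $\tilde B$ be the increment of $B$ during this stage and $x_2$ the position of $X$ at its end. If the first stage succeeded, Lemma \ref{lem:taylor}(b) with $\vartheta=0$ and Lemma \ref{lem:taylor}(c) show that the difference is now
\[
\Delta_0+\frac\delta t\Big(W+\sum_j\tilde B^j_t[W,V_j]\Big)(x_2)+\delta\,\Xi+O_2\big(\eta\eps+\eps\sqrt t+\eps^2/t^2\big),
\]
where
\[
\Xi=[W,V_0](x)+\frac1t\sum_{j,l}[[W,V_j],V_l](x)\int_0^t\tilde B^j\circ d\tilde B^l .
\]
Replacing $x_1$ by $x$ in $\Xi$ has only cost $O_2(\eta\eps)$. The vector $\Xi$ has mean $\mathcal TW(x)$ and bounded second moment. The term with the factor $\delta/t$ is a combination of steerable fields, so we remove it as in (ii). Lemma \ref{lem:average} concludes.

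(iv) Let $r=\eta^4$ and $t=r^2/\eta^2$. Steer by $\frac\delta rW(X_0)$ at scale $\eps/r$ with accuracy $\eta r$. Then use the synchronous coupling until $B^1$ has increased by $r$, or during a time $t$ at most. The level is missed with probability $O(\eta)$. Otherwise, if $x_2$ is the position of $X$, the same expansions give the difference
\[
\Delta_0+\frac\delta rW(x_2)+\delta\,[W,V_1](x_2)+O_2\big(\eta\eps+\eps t/r+\eps^2/r^2\big).
\]
Here $t/r=\eta^2$, and $x_2$ may be replaced by $X_0$ in the third term at a cost $O_2(\eta\eps)$. Finally, steer by $-\frac\delta rW(x_2)$ at scale $C\eps/r$ with accuracy $\eta r$, and apply Remark \ref{rem:power}.
\end{proof}

\section{Successful couplings}\label{sec:success}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We first check, using Proposition \ref{prop:steer}, that the steerable fields span $\R^N$ at $x_0$. In case (a) this is immediate. In case (b), the fields $V_1$, $V_2$, $[V_1,V_2]$, $\mathcal TV_1$ and $\mathcal TV_2$ are steerable. Modulo the first three, the last two equal $\frac12[[V_1,V_2],V_2]$ and $\frac12[[V_2,V_1],V_1]$ at $x_0$. In case (c), steerability is preserved by $W\mapsto[W,V_1]$. It is then also preserved by $W\mapsto[W,V_0]=\mathcal TW-\frac12[[W,V_1],V_1]$.

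Choose steerable fields $W_1,\dots,W_N$ that form a basis at every point of a closed ball $\bar B(x_0,2r)$. For $X_0$ in this ball, write $-\Delta_0=\sum_l\delta_lW_l(X_0)$, with $|\delta|\leq C|\Delta_0|$. Lemma \ref{lem:sum}, applied at scale $C\eta^k$, gives an integer $k$ with the following property. If $\eta$ is small enough and $|\Delta_0|\leq\eta^k$, there is a move of duration at most $\eta$ after which, with probability at least $1-\eta$,
\[
|X_T-X_0|\leq\eta\qquad\text{and}\qquad|\Delta_T|\leq C\eta^{k+1}\leq(\eta/2)^k .
\]

Let $x\neq x'$ be close to $x_0$ and put $\eta_0=|x-x'|^{1/k}$. We may assume that $|x-x_0|\leq r$ and $2\eta_0\leq r$. Perform this move successively with $\eta_n=2^{-n}\eta_0$, $n\geq0$, as long as no move fails. After a failure, or after the whole sequence, use the synchronous coupling. The resulting process $R$ is predictable and orthogonal, so $B'$ is a Brownian motion.

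With probability at least $1-2\eta_0$, no move fails. The moves then accumulate at a time at most $2\eta_0$, and $\Delta$ vanishes at that time by continuity.
\end{proof}

Theorem \ref{thm:local} transfers to a manifold in the usual way. In a chart around $x_0$, multiply the vector fields by a cut-off function equal to $1$ on a neighbourhood of $x_0$. Use the coupling above until one of the processes leaves this neighbourhood, and let them evolve independently afterwards. For starting points near $x_0$, an exit before time $C|x-x'|^\gamma$ has probability $O(|x-x'|^\gamma)$. The conclusion is thus unchanged.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Condition (a) or (b) of Theorem \ref{thm:local} holds at each point. Fix a Riemannian distance $d_R$ on $M$, so that $d_R\leq Cd_{cc}$. By compactness there are $r_0,C,\gamma>0$ with the following property. If $d_R(x,x')\leq r_0$, some co-adapted coupling, which we call the local coupling, satisfies
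\[
\pr(\tau>1)\leq Cd_R(x,x')^\gamma\leq\tfrac12 .
\]

Let $\mathcal U$ be a non-empty open set of diameter at most $r_0$. By Chow's theorem, any point can be joined to $\mathcal U$ by a horizontal curve. The support theorem \cite{SV} then gives $\pr_x(X_1\in\mathcal U)>0$. This probability is lower semicontinuous in $x$, so it is bounded below by some $p>0$.

A \emph{round} lasts two units of time. During the first, the processes are independent. During the second, they follow the local coupling if both start it in $\mathcal U$, and stay independent otherwise. From any pair of points, a round produces a meeting with probability at least $p^2/2$.

On $[0,1]$, use the local coupling if $d_R(x,x')\leq r_0$ and the independent coupling otherwise. Then perform rounds, and keep the processes together once they have met. This gives
\[
\pr(\tau>1+2n)\leq Cd_{cc}(x,x')^\gamma(1-p^2/2)^n\qquad(n\geq0).\qedhere
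\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kendall} for $d=1$]
Consider the free nilpotent group of step $s$ on two generators $e_0,e_1$, and the solution of $dX=X(e_0\,dt+e_1\circ dB)$. It encodes all iterated integrals of $(t,B_t)$ of length at most $s$. Compatible initial conditions are two points of the group with the same $e_0$-coordinate. After a left translation, both lie in $G_0=\exp\mathfrak n$, where $\mathfrak n$ is the ideal generated by $e_1$.

The process $Y_t=\exp(-te_0)X_t$ is a diffusion on $G_0$, with $V_1(g)=ge_1$ and $V_0(g)=ge_0-e_0g$. Left and right invariant fields commute. Hence bracketing with $V_0$ or $V_1$ acts on left invariant fields as $\ad_{e_0}$ or $\ad_{e_1}$, and condition (c) of Theorem \ref{thm:local} holds on $G_0$. So there is a neighbourhood $\mathcal U$ of the identity from which two copies of $Y$ can be made to meet before time $1$ with probability at least $1/2$.

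The automorphism $e_0\mapsto\lambda^2e_0$, $e_1\mapsto\lambda e_1$ maps $Y$ to a copy of $Y$ run at speed $\lambda^2$. For $\lambda$ small, it sends any two given points into $\mathcal U$. From any pair of points we thus have an attempt of finite duration which succeeds with probability at least $1/2$. Repeating these attempts gives a successful coupling.
\end{proof}

\section{Failure of co-adapted couplings in step three}\label{sec:failure}

Write the elements of $\G$ as $g=\exp\big(2(H+a+z)\big)$, with $H,a,z$ in the three layers, and set
\[
u=|H|^2,\qquad v=\tfrac12|a|^2,\qquad w=|z|^2 .
\]
For $g$ different from the identity, let $\rho(g)$ be the unique positive solution of
\begin{equation}\label{eq:rho}
\frac u{\rho^2}+\frac v{\rho^4}+\frac w{\rho^6}=1 .
\end{equation}
Put $\rho=0$ at the identity. The function $\rho$ is continuous, and smooth away from the identity. It is homogeneous of degree one for the dilations $(H,a,z)\mapsto(\lambda H,\lambda^2a,\lambda^3z)$.

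\begin{prop}\label{prop:submart}
For every co-adapted coupling $(X,X')$ of Brownian motions on $\G$ started from distinct points, $\log\rho(X_t^{-1}X'_t)$ is a local submartingale on $[0,\tau)$.
\end{prop}

The idea behind this statement is the following. Near the synchronous coupling, $z$ is driven by $a\odot dB$. The covariance of this noise has eigenvalues $|a|^2(\frac12,\frac12,\frac23)$. Their sum exceeds twice the largest, so $\log|z|$ drifts upwards however $a$ is chosen. The proof consists in checking that couplings far from the synchronous one lose, through $H$ and $a$, at least what they gain on $z$.

\subsection{Equations for the difference}

Following \cite{K07}, we use the half sum and the half difference of the driving noises. Let $g=X^{-1}X'=\exp\ell$ with $\ell=2(H+a+z)$, and let $S=\frac12(B'+B)$. We have $g^{-1}\circ dg=dB'-e^{-\ad_\ell}\circ dB$. The formula for the derivative of the exponential map gives
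\[
d\ell=\Big(1+\tfrac12\ad_\ell+\tfrac1{12}\ad_\ell^2\Big)\circ dB'-\Big(1-\tfrac12\ad_\ell+\tfrac1{12}\ad_\ell^2\Big)\circ dB .
\]
In Stratonovich form, this reads $dH=\frac12(dB'-dB)$ and
\begin{equation}\label{eq:strat}
da=H\times(\circ\,dS),\qquad dz=a\odot(\circ\,dS)-\tfrac13\big(H\times(\circ\,dH)\big)\odot H .
\end{equation}

With $K$ as in \eqref{eq:K}, define a symmetric matrix $\Sigma$ and a vector $\theta$ by
\[
\Sigma=\tfrac14(2I-K-K^T),\qquad\tfrac14\,q^T(K-K^T)p=\theta\cdot(q\times p)\quad(p,q\in\R^3).
\]
The covariation rates are then
\begin{equation}\label{eq:cov}
dH\,dH^T=\Sigma\,dt,\qquad dS\,dS^T=(I-\Sigma)\,dt,\qquad(q\cdot dH)(p\cdot dS)=\theta\cdot(q\times p)\,dt .
\end{equation}
In particular $dH\times dS=2\theta\,dt$. The rate of the quadratic variation of $p\cdot dS+q\cdot dH$ is the non-negative quadratic form
\[
\Gamma(p,q):=p^T(I-\Sigma)p+q^T\Sigma q+2\,\theta\cdot(q\times p).
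\]
Since $p\cdot dS+q\cdot dH=\frac12(p+q)\cdot dB'+\frac12(p-q)\cdot dB$, we have
\begin{equation}\label{eq:Gamma}
\Gamma(p,q)\leq\tfrac14\big(|p+q|+|p-q|\big)^2\leq|p|^2+|q|^2 .
\end{equation}

Let $(e_1,e_2,e_3)$ be a direct orthonormal basis. The matrix $\sum_i(H\times e_i)e_i^T$ is antisymmetric, so
\begin{equation}\label{eq:traceless}
\sum_i(H\times e_i)\odot e_i=0 .
\end{equation}
The It\^o correction for $z$ is $\frac12(H\times dS)\odot dS-\frac16(H\times dH)\odot dH$. By \eqref{eq:cov} and \eqref{eq:traceless}, it equals $-\frac23(H\times dH)\odot dH$. In It\^o form, \eqref{eq:strat} becomes
\begin{equation}\label{eq:ito}
\begin{aligned}
da&=H\times dS+\theta\,dt,\\
dz&=a\odot dS-\tfrac13(H\times dH)\odot H-\tfrac23\sum_{i,j}\Sigma_{ij}(H\times e_i)\odot e_j\,dt .
\end{aligned}
\end{equation}

We now compute the drifts of $u,v,w$ at a given point. Choose the basis so that $H=\sqrt u\,e_1$, and put
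\[
\sigma=\tr\Sigma,\qquad\sigma_\perp=\sigma-\Sigma_{11},\qquad D=-\tfrac43\sum_{i,j}\Sigma_{ij}(H\times e_i)\cdot ze_j .
\]
From \eqref{eq:odot}, \eqref{eq:cov} and \eqref{eq:ito}, we obtain
\begin{align*}
\operatorname{Drift}(u)&=\sigma,\\
\operatorname{Drift}(v)&=\tfrac u2(2-\sigma_\perp)+a\cdot\theta,\\
\operatorname{Drift}(w)&=v(3-\sigma)+\tfrac16a^T(I-\Sigma)a+\tfrac{u^2}{18}\sigma_\perp+\big(\tfrac u3\,a\cdot\theta-u\,a_1\theta_1\big)+D .
\end{align*}
The bracket in the last line is the cross variation of the two martingale terms of $z$. It comes from
\[
\big(a\cdot(H\times dH)\big)(H\cdot dS)=-u(a\cdot\theta-a_1\theta_1)\,dt,\qquad(a\cdot H)\big(dS\cdot(H\times dH)\big)=2u\,a_1\theta_1\,dt .
\]

Let $F$ be the sum of the three drifts. When $u+v+w=1$, it can be written
\begin{equation}\label{eq:F}
\begin{aligned}
F={}&u+3v+u\Sigma_{11}+\big(\tfrac u2+\tfrac{u^2}{18}\big)\sigma_\perp+w\sigma+\tfrac16a^T(I-\Sigma)a\\
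&+\big(1+\tfrac u3\big)a\cdot\theta-u\,a_1\theta_1+D .
\end{aligned}
\end{equation}
Finally, the martingale part of $u+2v+3w$ is $2(p\cdot dS+q\cdot dH)$, where
\begin{equation}\label{eq:pq}
m=a\times H,\qquad p=m+3za,\qquad q=H+H\times zH .
\end{equation}

\subsection{Two inequalities}

In this subsection $u+v+w=1$. We set
\[
Q=u+4v+9w=1+3v+8w,\qquad\Lambda=u+v(2+w),\qquad\Gamma_0=\Gamma\big(\tfrac23m,H\big).
\]

\begin{lem}\label{lem:first}
For every matrix $K$ of norm at most $1$, we have $F\geq\Gamma_0+\Lambda$.
\end{lem}

\begin{proof}
Both sides are affine in $K$, so we may assume that $K$ is orthogonal. We have $|m|^2=u(2v-a_1^2)$ and $H\times m=u(a-a_1e_1)$. Therefore
\[
\Gamma_0\leq\tfrac49u(2v-a_1^2)+u\Sigma_{11}+\tfrac43u(a\cdot\theta-a_1\theta_1).
\]
Subtract this and $\Lambda$ from \eqref{eq:F}, and use
\[
v(1-w)-\tfrac89uv\geq v^2,\qquad\tfrac49a_1^2+\tfrac13a_1\theta_1\geq-\tfrac1{16}\theta_1^2 .
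\]
We find $F-\Gamma_0-\Lambda\geq Z$, where
\[
Z:=v^2+\tfrac u2\sigma_\perp-\tfrac u{16}\theta_1^2+w\sigma+\tfrac16a^T(I-\Sigma)a+(v+w)\,a\cdot\theta+D .
\]

There is a unit vector $n$ such that $Kn=\pm n$ and $K$ acts on $n^\perp$ as a rotation of some angle $\psi\in[0,\pi]$. Put $s=\sin\frac\psi2$ and $c=\cos\frac\psi2$. Let $\kappa=0$ if $Kn=n$, and $\kappa=1$ otherwise. Then
\[
\Sigma=s^2I+(\kappa-s^2)nn^T,\qquad\theta=\pm sc\,n .
\]
By \eqref{eq:traceless}, $D=-\frac43(\kappa-s^2)(H\times n)\cdot zn$. With $\nu=1-n_1^2$, \eqref{eq:zbounds} gives
\[
|D|\leq\tfrac{2\sqrt2}3\,|\kappa-s^2|\sqrt{u\nu w}\leq|\kappa-s^2|\big(\tfrac u2\nu+\tfrac49w\big).
\]

\emph{Case $\kappa=0$.} Here $\sigma=2s^2$, $\sigma_\perp=s^2(\nu+2n_1^2)$, $\theta_1^2\leq s^2n_1^2$ and $I-\Sigma\geq nn^T$. Hence
\begin{align*}
Z&\geq v^2+\tfrac{14}9ws^2+\tfrac16(a\cdot n)^2-(v+w)sc\,|a\cdot n|\\
&\geq v^2+\tfrac{14}9ws^2-\tfrac32(v+w)^2s^2c^2 .
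\end{align*}
With $b=(v+w)s^2\leq s^2$, we have
\[
(v+w)^2s^2c^2=wb+vb-b^2\leq ws^2+\tfrac14v^2 .
\]
Thus $Z\geq\frac58v^2+\frac1{18}ws^2\geq0$.

\emph{Case $\kappa=1$.} Here $\sigma=1+2s^2$, $\sigma_\perp=2s^2+c^2\nu$ and $\theta_1^2\leq s^2$. Hence
\[
Z\geq v^2+\tfrac{15}{16}us^2+w\big(\tfrac12+2s^2\big)-(v+w)\sqrt{2v}\,sc .
\]
Since $v=v^2+v(u+w)$ and $v\leq1$,
\[
v\sqrt{2v}\,sc\leq v^2c^2+\tfrac12vs^2\leq v^2+\tfrac12(u+w)s^2,\qquad w\sqrt{2v}\,sc\leq w\big(\tfrac12+s^2\big).
\]
Thus $Z\geq\frac7{16}us^2+\frac12ws^2\geq0$.
\end{proof}

\begin{lem}\label{lem:second}
Let $E=\big|\frac23m+3za\big|^2+\big|\frac12H+H\times zH\big|^2$. Then $E\leq\big(\frac Q2-\frac14\big)\Lambda$.
\end{lem}

\begin{proof}
We have $|m|^2\leq2uv$ and $m\perp a$. By \eqref{eq:zbounds},
\[
|m\cdot za|\leq\sqrt2\,v\sqrt{uw},\qquad|za|^2\leq\tfrac43vw,\qquad|H\times zH|^2\leq\tfrac12u^2w .
\]
Using $4\sqrt2\,v\sqrt{uw}\leq3uw+\frac83v^2$, we get
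\[
E\leq\tfrac89uv+3uw+\tfrac83v^2+12vw+\tfrac u4+\tfrac12u^2w .
\]
Now $\frac Q2-\frac14=\frac14+\frac32v+4w$. Expanding the product gives
\[
\big(\tfrac Q2-\tfrac14\big)\Lambda-E\geq uw\big(1-\tfrac u2\big)+v\Big(\tfrac12+\tfrac{11}{18}u+\tfrac13v+\tfrac32vw-\tfrac{15}4w+4w^2\Big).
\]
As $1-\frac u2\geq v$, the right-hand side is at least
\[
v\Big(\tfrac12+\big(\tfrac13+w\big)(u+v)-\tfrac{15}4w+4w^2\Big)=v\Big(\tfrac56-\tfrac{37}{12}w+3w^2\Big).
\]
The last polynomial has discriminant $\frac{1369}{144}-10<0$, so it is positive.
\end{proof}

\subsection{The processes never meet}

\begin{proof}[Proof of Proposition \ref{prop:submart}]
Let $\phi=2\log\rho$. The drift of $\phi$ is a function of $g$ and $K$. By homogeneity, it suffices to prove that it is non-negative when $\rho(g)=1$, that is, when $u+v+w=1$.

Let $\mu$ be this drift and let $\lambda^2$ be the rate of the quadratic variation of $\phi$. Apply It\^o's formula to \eqref{eq:rho}, written as $e^{-\phi}u+e^{-2\phi}v+e^{-3\phi}w=1$. At $\phi=0$ this gives
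\[
(u+2v+3w)\,\mu=F+\frac Q2\lambda^2-\frac{d}{dt}\langle u+2v+3w,\phi\rangle .
\]
With $p,q$ as in \eqref{eq:pq}, the covariation rate is at most $2\lambda\sqrt{\Gamma(p,q)}$. Minimising over $\lambda$, we obtain
\begin{equation}\label{eq:key}
(u+2v+3w)\,\mu\geq F-\frac2Q\,\Gamma(p,q).
\end{equation}

We now write
\[
(p,q)=\tfrac12\big(\tfrac23m,H\big)+\big(\tfrac23m+3za,\ \tfrac12H+H\times zH\big).
\]
The triangle inequality for $\sqrt\Gamma$, \eqref{eq:Gamma} and Lemma \ref{lem:second} give
\[
\sqrt{\Gamma(p,q)}\leq\tfrac12\sqrt{\Gamma_0}+\sqrt E\leq\tfrac12\sqrt{\Gamma_0}+\sqrt{\tfrac Q2-\tfrac14}\,\sqrt\Lambda .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:first},
\[
\Gamma(p,q)\leq\frac Q2(\Gamma_0+\Lambda)\leq\frac Q2F .
\]
In view of \eqref{eq:key}, $\mu\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polar}]
\emph{The group $\G$.} Let $\rho_t=\rho(X_t^{-1}X'_t)$ and $0<r_1<\rho_0<r_2$. Stopped when $\rho_t$ leaves $(r_1,r_2)$, the process $\log\rho_t$ is a bounded submartingale. Therefore
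\[
\pr(\rho_t\text{ reaches }r_1\text{ before }r_2)\leq\frac{\log(r_2/\rho_0)}{\log(r_2/r_1)} .
\]
Letting $r_1\to0$ and then $r_2\to\infty$ shows that $\tau=\infty$ almost surely.

We can apply this conditionally on the past at each rational time. By continuity of the paths, for any starting points, two co-adapted Brownian motions on $\G$ almost surely never agree after a time at which they differ.

\emph{The groups $\F_{d,s}$.} For each set $I$ of three indices, let $\pi_I:\F_{d,s}\to\G$ be the homomorphism sending $(e_i)_{i\in I}$ to the standard basis of the first layer and the other generators to $0$. The images $\pi_I(X)$ and $\pi_I(X')$ are co-adapted Brownian motions on $\G$.

On the event $\{\tau<\infty\}$, these images agree at time $\tau$, hence on all of $[0,\tau]$. This holds for every $I$, so $B=B'$ on $[0,\tau]$. Then $X'_tX_t^{-1}$ is constant on $[0,\tau]$, which forces $X_0=X'_0$. For distinct starting points, the event $\{\tau<\infty\}$ is thus negligible.

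\emph{The compact quotients.} Let $\Pi$ be the lattice. A co-adapted coupling on $\Pi\backslash\F_{d,s}$ lifts to a co-adapted coupling $(X,X')$ on $\F_{d,s}$. A meeting in the quotient is a meeting of $hX$ and $X'$ for some $h\in\Pi$. Each pair $(hX,X')$ is a co-adapted coupling started from distinct points, and $\Pi$ is countable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kendall} for $d\geq3$]
Any two distinct points of $\F_{d,3}$ give compatible initial conditions for $B$ and its double and triple integrals. A co-adapted coupling of these quantities is a co-adapted coupling of Brownian motions on $\F_{d,3}$. By Theorem \ref{thm:polar}, it almost surely fails.
\end{proof}

\begin{appendices}
\section{Short time expansions}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:taylor}]
Part (a) follows from the It\^o form of the equations for $X$ and $\Phi$, and from Doob's inequality.

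In (b), $X'$ solves an equation driven by $B$ whose vector fields depend smoothly on $\vartheta$. The solution is smooth in the starting point and in $\vartheta$. Its derivatives have bounded moments, uniformly on the time interval $[0,1]$ (see \cite[Chapter 4]{Kun}). Taylor's formula gives the stated expansion of $\Delta_T$, where $U$ is the derivative in $\vartheta$ at $0$.

This process $U$, and the process $U=\Phi W(X_0)-W(X)$ needed for (c), both solve an equation of the form
\[
dU=\sum_{l=0}^dDV_l(X)U\circ dB^l+W_0(X)\,dt+\sum_{j=1}^dW_j(X)\circ d\beta^j,\qquad U_0=0 .
\]
For (b), $\beta=JB$, $W_0=0$ and $W_j=V_j$. For (c), $\beta=B$ and $W_j=[W,V_j]$ for $0\leq j\leq d$.

Put $\hat U=U-\sum_{j\geq1}\beta^jW_j(X)$. The Stratonovich chain rule gives
\[
d\hat U=\sum_{l=0}^dDV_l(X)\hat U\circ dB^l+W_0(X)\,dt+\sum_{j=1}^d\sum_{l=0}^d\beta^j\,[W_j,V_l](X)\circ dB^l .
\]
By the It\^o form of this equation and Gronwall's lemma, $\sup_{[0,t]}|\hat U|=O_2(t)$. The first sum, including its It\^o correction, therefore contributes $O_2(t^{3/2})$ to $\hat U_T$. So do the terms with $l=0$ in the double sum. Replacing $X$ by $X_0$ in the remaining terms also costs $O_2(t^{3/2})$. Hence
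\[
U_T=\sum_{j\geq1}\beta^j_TW_j(X_T)+T\,W_0(X_0)+\sum_{j,l\geq1}[W_j,V_l](X_0)\int_0^T\beta^j\circ dB^l+O_2(t^{3/2}),
\]
which gives both (b) and (c).
\end{proof}
\end{appendices}

\begin{thebibliography}{99}

\bibitem{ABBF} M. Arnaudon, M. B\'en\'efice, M. Bonnefont and D. F\'eral. A coupling strategy for Brownian motions at fixed time on Carnot groups using Legendre expansion. arXiv:2407.04321.

\bibitem{BGM} S. Banerjee, M. Gordina and P. Mariano. Coupling in the Heisenberg group and its applications to gradient estimates. \emph{Ann. Probab.} 46 (2018).

\bibitem{BK} S. Banerjee and W. S. Kendall. Coupling polynomial Stratonovich integrals: the two-dimensional Brownian case. \emph{Electron. J. Probab.} 23 (2018), 1--43.

\bibitem{BCK} G. Ben Arous, M. Cranston and W. S. Kendall. Coupling constructions for hypoelliptic diffusions: two examples. In \emph{Stochastic Analysis}, Proc. Sympos. Pure Math. 57, Amer. Math. Soc., 1995.

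\bibitem{Ben1} M. B\'en\'efice. Couplings of Brownian motions on $SU(2)$ and $SL(2,\R)$. arXiv:2305.10017.

\bibitem{Ben2} M. B\'en\'efice. Non co-adapted couplings of Brownian motions on subRiemannian manifolds. arXiv:2312.14512.

\bibitem{Ben3} M. B\'en\'efice. Non co-adapted couplings of Brownian motions on free, step 2 Carnot groups. arXiv:2407.06593.

\bibitem{BJ} M. Bonnefont and N. Juillet. Couplings in $L^p$ distance of two Brownian motions and their L\'evy area. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020), 543--565.

\bibitem{BCS} N. Bou-Rabee, S. Cox and R. Schieven. On couplings for kinetic Langevin diffusions. arXiv:2605.31088.

\bibitem{HS} W. Hebisch and A. Sikora. A smooth subadditive homogeneous norm on a homogeneous group. \emph{Studia Math.} 96 (1990).

\bibitem{K07} W. S. Kendall. Coupling all the L\'evy stochastic areas of multidimensional Brownian motion. \emph{Ann. Probab.} 35 (2007). arXiv:math/0512336.

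\bibitem{K10} W. S. Kendall. Coupling time distribution asymptotics for some couplings of the L\'evy stochastic area. arXiv:1002.4348.

\bibitem{KP} W. S. Kendall and C. J. Price. Coupling iterated Kolmogorov diffusions. \emph{Electron. J. Probab.} 9 (2004), 382--410.

\bibitem{Kun} H. Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{LR} T. Lindvall and L. C. G. Rogers. Coupling of multidimensional diffusions by reflection. \emph{Ann. Probab.} 14 (1986).

\bibitem{LN} L. Luo and R. W. Neel. Non-Markovian maximal couplings and a vertical reflection principle on a class of sub-Riemannian manifolds. arXiv:2402.13976.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan. On the support of diffusion processes with applications to the strong maximum principle. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol. III, 1972.

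\end{thebibliography}

\end{document}
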